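# Cluster theta functions count holomorphic disks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gross, Hacking, Keel and Kontsevich (GHKK) defined theta functions by broken lines and predicted that they count holomorphic disks. We prove this for every theta function of every skew-symmetrizable seed of full rank, in any dimension. We deduce that monotone cluster tori in Fano compactifications of cluster varieties have the GHKK superpotential as their disk potential. This proves the conjectures of Cho–Kim–Kim–Park and Kim on the disk potentials of $G/P$ and $G/U$, for all Lie types and all seeds.

## 1. Introduction

### 1.1. Previous results

Broken lines are meant to be tropical substitutes for holomorphic disks. The GHKK superpotential, the sum of the theta functions of the boundary divisors, is accordingly expected to be a disk potential [GHKK]. Cho–Kim–Kim–Park [CKKP1, CKKP2] attached a monotone torus $N_{\mathsf s}$ to each seed $\mathsf s$ of a flag variety. The expectation is stated as a conjecture for these tori in [CKKP1, §1.1], and for their lifts to $G/U$ in [K].

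The best previous results are the following.

* Kim [K] proved the conjecture for $SL_{n+1}/U$ and seeds given by reduced words of small index. He uses computations [NNU, CKLP] that need a small toric resolution. The related conjecture for Grassmannians [Ca] is known for all seeds of $Gr(2,n)$ [NU].
* In complex dimension two, disks have been matched with tropical curves and mutations [BCHL, PT, VW].
* For more general toric degenerations there are results on the Newton polytope of the potential [GM, BGM, CKKP1]. They do not determine all its coefficients.
* In higher dimension, theta functions have been related to non-archimedean disks [KY] and to log Gromov–Witten invariants [M2, AB]. These results do not compute counts of disks with boundary on a real torus.

### 1.2. Notation

Let $N=\mathbb Z^n$ have basis $e_j$ and dual $M$. Let $T=(\mathbb C^*)^n$ have coordinates $x_j$. We write $t^v\in T$ for $v\in N$, and $x^m\in\mathbb C^*$ for $m\in M$.

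A seed has mutable indices $I\subset\{1,\dots,n\}$ and an extended exchange matrix with rows $m_i\in M$, $i\in I$. There are positive integers $\delta_i$ with $\delta_i\langle m_i,e_j\rangle=-\delta_j\langle m_j,e_i\rangle$ for $i,j\in I$. We assume *full rank*: the $m_i$ are linearly independent. This always holds with principal coefficients.

For $\gamma=\sum_{i\in I}d_ie_i$ and $v\in N$ put
$$\gamma^*=\sum d_i\delta_im_i,\qquad \{\gamma,v\}=\langle\gamma^*,v\rangle .$$
The map $\gamma\mapsto\gamma^*$ is injective, and the bracket is skew on the span of the $e_i$, $i\in I$. Write $\gamma\ge0$ if all $d_i\ge0$.

Glue the smooth varieties
$$\mathcal A_i=\{x_ix_i'=1+x^{m_i},\ x_j\ne0\text{ for }j\ne i\},\qquad i\in I,$$
along $T$. The result $\mathcal A$ is the cluster variety up to codimension two [GHK]. The complement of $T$ is the disjoint union of the divisors $E_i=\{x_i=0\}$. Put
$$\operatorname{Log}x=(-\log|x_j|)_j\in N_{\mathbb R},\qquad L_r=\operatorname{Log}^{-1}(r).$$

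The cluster scattering diagram in $N_{\mathbb R}$ is the consistent completion, by outgoing walls, of the walls $m_i^\perp$ acting by $z^v\mapsto z^v(1+z^{e_i})^{\pm\langle m_i,v\rangle}$. Call $r$ *generic* if $\langle\gamma^*,r\rangle\neq0$ for all $\gamma>0$. Broken lines with initial exponent $p\in N$ and generic endpoint $r$ define
$$\vartheta_{p,r}=\sum_{\gamma\ge0}c_\gamma(p,r)\,z^{p+\gamma},\qquad c_\gamma(p,r)\in\mathbb Z_{\ge0}.$$

Every point of the chamber $C^+=\{r:\langle m_i,r\rangle>0\text{ for all }i\}$ is generic. For $r\in C^+$, the series $\vartheta_p:=\vartheta_{p,r}$ is the GHKK theta function on the dual $\mathcal X$-variety, written in the chart of our seed. Conventions differ by $z\mapsto z^{-1}$: our $z^{e_j}$ is the inverse of the $j$-th $\mathcal X$-coordinate of [K].

### 1.3. Results

Let $\mathbb D$ be the open unit disk. Let $\mathcal G$ be the Hilbert manifold of holomorphic maps $g:\overline{\mathbb D}\to T$ of Sobolev class $W^{3,2}$. Define $\mathcal M(p,\gamma;g)$ to be the set of holomorphic maps $u:\overline{\mathbb D}\setminus\{0\}\to\mathcal A$ such that:

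* $\zeta^{-p}u(\zeta)$ extends over $0$ with value in $T$;
* $u\cdot E_i=d_i$ for all $i\in I$;
* $u$ satisfies the boundary condition
$$\operatorname{Log}u=\operatorname{Log}g\ \text{ on }S^1,\qquad u(1)=g(1).\tag{1}$$

If $g$ is a constant $x\in L_r$, these are disks with boundary on $L_r$ passing through $x$. They have boundary class $p+\gamma$ and meet infinity once, with contact order $p$. Varying $g$ perturbs the boundary condition.

The linearized problem is $\bar\partial$ on $\mathcal E=u^*T\mathcal A$, extended over $0$ by the frame $x_j\partial/\partial x_j$. It acts on sections which, in this frame, are imaginary on $S^1$ and vanish at $1$. We call $u$ *regular* if this operator is bijective. A regular disk has the usual sign from the invariant spin structure on the torus, normalized so that the toric disk $g\zeta^p$ counts $+1$. "Generic $g$" means $g$ in a residual set.

**Theorem A.** *Fix $p\in N$, $\gamma\ge0$ and a generic $r$. For generic $g$ with $\operatorname{Log}g$ uniformly close to $r$, the set $\mathcal M(p,\gamma;g)$ is finite and regular, and its signed count is $c_\gamma(p,r)$.*

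Thus the wall-crossing of the totally real tori $L_r$ is given exactly by the cluster scattering diagram. No affineness or finite generation is assumed.

For a monotone Lagrangian torus, let $n_\beta$ be the usual count of Maslov index two disks in the class $\beta$ through a point.

**Theorem B.** *Let $X$ be a smooth Fano variety and $D=\sum D_l$ a reduced anticanonical divisor. Suppose that $\mathcal O(X\setminus D)$ is an upper cluster algebra of full rank, with frozen variables inverted. Fix any seed and put $p_l=(\operatorname{ord}_{D_l}x_j)_j\in N$.*

1. *If $r$ is generic and $L_r$ is a monotone Lagrangian for some Kähler form on $X$, then*
$$W_q:=\sum_\beta n_\beta\Big(\prod_l q_l^{\beta\cdot D_l}\Big)z^{\partial\beta}=\sum_l q_l\,\vartheta_{p_l,r}.$$
2. *If some seed in the mutation class has a maximal green sequence, then such a Kähler form exists whenever all $\langle m_i,r\rangle$ are large. The disk potential of this torus is the GHKK superpotential $\sum_l\vartheta_{p_l}$.*

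**Theorem C.** *Let $G$ be simply connected and semisimple. Both parts of Theorem B apply to every $G/P$ and every seed $\mathsf s$. The tori $N_{\mathsf s}$ of [CKKP1, CKKP2] have disk potential $\sum_l\vartheta_{p_l}$. For $P=B$, the lift of $N_{\mathsf s}$ to $G/U$ has as its disk potential the GHKK superpotential of $G/U$ in the chart $\mathsf s$.*

**Corollary D.** *All the tori $N_{\mathsf s}$ are non-displaceable. For a generic $B$-field, the monotone Fukaya category of $G/B$ is split-generated by any one $N_{\mathsf s}$, equipped with $\dim H^*(G/B)$ local systems.*

To prove Theorem A we write disks as Blaschke products, as Cho–Oh [CO] and Auroux [Au] do. This reduces the count to degrees of explicit maps of configuration spaces. The main new step, in §3, shows that these degrees exist although the maps are not proper. We evaluate them in a tropical limit, in the spirit of Mikhalkin and Nishinou–Siebert, and compare with the perturbation method of [GPS].

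## 2. Disks as solutions of finitely many equations

Fix $p,\gamma,r$. Choose $\varepsilon$ with $0<\varepsilon<|\langle\eta^*,r\rangle|$ for all $0<\eta\le\gamma$. The closeness required in Theorem A is
$$\sum_i d_i\delta_i\sup|\langle m_i,\operatorname{Log}g-r\rangle|\le\varepsilon.\tag{2}$$

For $y\in\mathbb D$ put
$$B_y(\zeta)=\frac{1-\bar y}{1-y}\cdot\frac{\zeta-y}{1-\bar y\zeta}.$$
Then $|B_y|=1$ on $S^1$, $B_y(1)=1$ and $B_0(\zeta)=\zeta$. The function $\rho(y,y')=|B_y(y')|$ is the pseudo-hyperbolic metric. It tends to $1$ if one point tends to $S^1$ while the other stays in a compact subset of $\mathbb D$.

A *weighted set* is a finite set $A$ whose elements have types $\tau(a)\in I$ and integer weights $w_a\ge1$. Put
$$\gamma_a=w_ae_{\tau(a)},\qquad m_a=m_{\tau(a)},\qquad\kappa_a=w_a\delta_{\tau(a)},$$
so that $\gamma_a^*=\kappa_am_a$. We always assume $\sum\gamma_a=\gamma$. Let $A_0$ be the weighted set with all weights equal to $1$. We also use an extra label $0$, with $\gamma_0=p$ and $\zeta_0=0$, and we write $\gamma_S=\sum_{a\in S}\gamma_a$.

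Define
$$\mathcal C_A=\{(\zeta_a)\in(\mathbb D\setminus0)^A:\ \zeta_a\ne\zeta_b\text{ if }\tau(a)\ne\tau(b)\}.$$
To a configuration attach
$$u(\zeta)=g(\zeta)\,\zeta^p\prod_{a\in A}B_{\zeta_a}(\zeta)^{\gamma_a},\qquad \Phi_a=u^{m_a}(\zeta_a).\tag{3}$$
Since $\langle m_i,e_i\rangle=0$, this defines a smooth map $\Phi:\mathcal C_A\to(\mathbb C^*)^A$. We study the equation $\Phi=-\mathbf 1:=(-1,\dots,-1)$.

For distinct points $y_0=0,y_1,\dots,y_k$ and vectors $v_l\in N$, consider $u=g\prod_l B_{y_l}^{v_l}$. Let $c_l\in T$ be the value at $y_l$ of $(\zeta-y_l)^{-v_l}u$, called the *leading coefficient*. Let $c_l'\in N_{\mathbb C}$ be its logarithmic derivative there.

**Lemma 1.** *Fix the $v_l$ and a smooth locally closed subvariety $Z\subset(T\times N_{\mathbb C})^{k+1}$. For generic $g$, the map $(y_1,\dots,y_k)\mapsto(c_l,c'_l)_{l=0}^k$ is transverse to $Z$. In particular it misses $Z$ if $\operatorname{codim}_{\mathbb C}Z>k$.*

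*Proof.* Multiplying $g$ by the exponential of a polynomial changes its $1$-jets at the $y_l$ arbitrarily. Apply parametric transversality. ∎

Apply this to the conditions $c_a^{m_a}=-1$, with or without one further condition $\langle m_a,c_a'\rangle=0$. For generic $g$ and every weighted set we obtain:

> **(G)** At a solution of $\Phi=-\mathbf 1$ with distinct points, $d\Phi$ is invertible and $(u^{m_a})'(\zeta_a)\ne0$ for all $a$.

**Lemma 2.** *For generic $g$, formula (3) identifies $\mathcal M(p,\gamma;g)$ with the solutions of $\Phi=-\mathbf 1$ for $A_0$ having distinct points, modulo the free action of $\prod_i\mathfrak S_{d_i}$. Each disk is regular, and its sign is that of $\det_{\mathbb R}d\Phi$.*

*Proof.* Given a disk $u$, let the $\zeta_a$ be the points mapping to the $E_i$, weighted by multiplicity. The quotient of $u$ by the product in (3) maps $\overline{\mathbb D}$ to $T$. It has modulus one on $S^1$ and value $1$ at $1$, so it equals $1$.

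If $\tau(a)=i$, then $x_i'\circ u$ is holomorphic at $\zeta_a$ exactly when $1+u^{m_a}$ vanishes there to order at least $w_a$. Hence $\Phi=-\mathbf 1$, and (G) forces $w_a=1$. Conversely, every solution for $A_0$ with distinct points gives a disk.

Let $\mathcal E'$ be the sheaf of $N_{\mathbb C}$-valued holomorphic functions with at most a simple pole at each $\zeta_a$, with residue in $\mathbb Ce_{\tau(a)}$. Differentiating $x_ix_i'=1+x^{m_i}$ shows that $\mathcal E\subset\mathcal E'$ is the kernel of the complex-linear functionals
$$\psi_a(\xi)=u^{m_a}(\zeta_a)\,\langle m_a,\xi\rangle(\zeta_a)-(u^{m_a})'(\zeta_a)\operatorname{Res}_{\zeta_a}\xi_{\tau(a)}.$$
So there are exact sequences
$$0\to N\otimes\mathcal O\to\mathcal E'\xrightarrow{-\operatorname{Res}}\mathbb C^{A_0}\to0,\qquad 0\to\mathcal E\to\mathcal E'\xrightarrow{\ \psi\ }\mathbb C^{A_0}\to0.$$
Spin orientations are compatible with such sequences, with the complex orientation on the quotient. Indeed, they are defined by pinching the interior of the disk off to a sphere [FOOO, §8.1], and on the sphere everything is complex-linear.

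The boundary problem for $N\otimes\mathcal O$ is bijective with sign $+1$. Hence the problem for $\mathcal E'$ is surjective, and $-\operatorname{Res}$ is an oriented isomorphism from its kernel to $\mathbb C^{A_0}$. The kernel element corresponding to $(\dot\zeta_a)$ is the logarithmic variation of (3), and $\psi$ sends it to $d\Phi(\dot\zeta)$. The second sequence and (G) now give regularity and the sign. ∎

## 3. The degree of $\Phi$

Fix a nonempty weighted set $A$. For $\lambda\in(\mathbb C^*)^A$ and $S\subset A$ put
$$\lambda_S=\prod_{a\in S}\lambda_a^{\kappa_a},\qquad\theta_a(\lambda)=-\log|\lambda_a|-\langle m_a,r\rangle,\qquad\theta_S=\sum_{a\in S}\kappa_a\theta_a .$$
Let $\theta^0=\theta(-\mathbf 1)$, so $\theta^0_S=-\langle\gamma_S^*,r\rangle$. The set
$$\mathcal V=\{\lambda:\ \operatorname{sgn}(\theta_S^0)\,\theta_S(\lambda)>\varepsilon\text{ for all nonempty }S\subset A\}$$
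is the product of an open convex set and a compact torus. It contains $-\mathbf 1$. Taking absolute values in (3) gives
$$\theta_a(\Phi)=\langle m_a,\operatorname{Log}g(\zeta_a)-r\rangle-\sum_{b\in A\cup\{0\}}\langle m_a,\gamma_b\rangle\log\rho(\zeta_a,\zeta_b).\tag{4}$$
Here and below, terms with zero coefficient or zero exponent are omitted.

**Lemma 3.** *If $\Phi\to\lambda\in\mathcal V$ along a sequence of configurations, then the points stay in a compact subset of $\mathbb D$. This remains true if $g$ varies subject to (2).*

*Proof.* Pass to a subsequence converging in $\overline{\mathbb D}^A$. Let $S$ be the set of labels whose points tend to $S^1$. Multiply (4) by $\kappa_a$ and sum over $a\in S$. The terms with $b\in S$ cancel by skew-symmetry, and those with $b\notin S$ tend to zero. Thus $|\theta_S(\lambda)|\le\varepsilon$, so $S$ is empty. ∎

Call $\lambda$ an *asymptotic value* if $\Phi\to\lambda$ along a sequence leaving every compact subset of $\mathcal C_A$. The asymptotic values form a closed set $\Sigma$, and $\Phi$ is proper over its complement.

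**Lemma 4.** *Let $\lambda\in\Sigma\cap\mathcal V$. There are a decomposition $A=S_0\sqcup\dots\sqcup S_k$, in which only $S_0$ may be empty, and distinct points $y_0=0,y_1,\dots,y_k\in\mathbb D$ with the following properties.*

*(a) The leading coefficients $c_l$ of $g\,\zeta^{p}\prod_{l\ge0}B_{y_l}^{\gamma_{S_l}}$ satisfy*
$$c_l^{\gamma_{S_l}^*}=\pm\lambda_{S_l}\qquad(1\le l\le k).\tag{5}$$

*(b) For some $l\ge0$ there are disjoint nonempty sets $P_1,\dots,P_h\subset S_l$, with $h\ge1$, and distinct $s_1,\dots,s_h\in\mathbb C^*$ such that, with $\eta_i=\gamma_{P_i}$,*
$$c_l^{\eta_i^*}\prod_{j\ne i}(1-s_j/s_i)^{\{\eta_i,\eta_j\}}=\pm\lambda_{P_i}\qquad(1\le i\le h).\tag{6}$$
*If this $l$ is nonzero, then in addition*
$$\text{the }\eta_i\text{ are not all proportional, and }\textstyle\{\eta_i,\sum_j\eta_j\}=0\text{ for all }i.\tag{7}$$

*Proof.* We pass to subsequences freely. By Lemma 3 all points converge in $\mathbb D$. Let $S_l$ be the set of labels with limit $y_l$. Put $\hat S_0=S_0\cup\{0\}$, and $\hat S_l=S_l$ for $l\ge1$. For $P\subset S_l$, formula (3) gives
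$$\prod_{a\in P}\Phi_a^{\kappa_a}=\pm(1+o(1))\,c_l^{\gamma_P^*}\prod_{a\in P}\ \prod_{b\in\hat S_l\setminus P}(\zeta_a-\zeta_b)^{\{\gamma_a,\gamma_b\}},\tag{8}$$
because the factors with both labels in $P$ cancel in pairs up to sign. Taking $P=S_l$ proves (5).

The limit configuration is not in $\mathcal C_A$. So either $S_0\ne\emptyset$, or some $S_l$ with $l\ge1$ contains two types.

*Case 1: $S_0\neq\emptyset$.* Let $\epsilon=\max_{a\in S_0}|\zeta_a|$, which tends to $0$. Let $s_1,\dots,s_h$ be the distinct nonzero limits of the $\zeta_a/\epsilon$, and let $P_i$ be the corresponding sets of labels. For $P=P_i$, the right side of (8) is
$$\pm(1+o(1))\,c_0^{\eta_i^*}(\epsilon s_i)^{\{\eta_i,\,p+\gamma_{S_0}\}}\prod_{j\ne i}(1-s_j/s_i)^{\{\eta_i,\eta_j\}}.$$
Its limit is finite and nonzero. So the exponent of $\epsilon$ vanishes, and (6) follows.

*Case 2: $l\ge1$ and $S_l$ contains two types.* Put $\sigma=\gamma_{S_l}$ and $Q_0=S_l$. Suppose $Q_t$ has been chosen with $\gamma_{Q_t}$ a positive multiple of $\sigma$. It contains two types, so its diameter $\epsilon_t$ is positive. After translating and rescaling by $\epsilon_t$, it splits into at least two subsets according to the limit positions. If all their classes are proportional to $\sigma$, let $Q_{t+1}$ be one of them. Otherwise stop.

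The sets shrink, so the process stops. Let $P_1,\dots,P_h$ be the subsets at the last step and $s_i$ their limit positions. In (8) for $P=P_i$, the exponent of every $\epsilon_t$ is a positive multiple of $\{\eta_i,\sigma\}$. All $\epsilon_t$ tend to $0$, so $\{\eta_i,\sigma\}=0$. This proves (7).

The subsets split off at earlier steps have classes proportional to $\sigma$, so they contribute $1+o(1)$ to (8). Hence
$$c_l^{\eta_i^*}\prod_{j\ne i}(s_i-s_j)^{\{\eta_i,\eta_j\}}=\pm\lambda_{P_i}.$$
By (7), this product is invariant under affine changes of the $s_i$. Translating so that all $s_i\neq0$ gives (6). ∎

**Lemma 5.** *Fix classes $\eta_i>0$ and the right sides of (6). Let $Z\subset T$ be the constructible set of values $c_l$ for which (6) has a solution with distinct nonzero $s_i$. Then $\operatorname{codim}Z\ge1$. If (7) holds, then $\operatorname{codim}Z\ge2$.*

*Proof.* Put $\omega_{ij}=\{\eta_i,\eta_j\}$ and $\pi_t=\sum_js_j^t\eta_j$. Let $(\xi,\dot s)$ be tangent to the solution variety, where $\xi=d\log c_l\in N_{\mathbb C}$. Then
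$$\langle\eta_i^*,\xi\rangle=-\sum_{j\ne i}\omega_{ij}\Big(\frac{\dot s_i-\dot s_j}{s_i-s_j}-\frac{\dot s_i}{s_i}\Big).\tag{9}$$
For $k\ge1$, skew-symmetry gives
$$\sum_{i\ne j}\omega_{ij}s_i^k\frac{\dot s_i-\dot s_j}{s_i-s_j}=\sum_{i\ne j}\omega_{ij}\dot s_i\frac{s_i^k-s_j^k}{s_i-s_j}=\sum_{t=0}^{k-1}\sum_i\dot s_is_i^{k-1-t}\{\eta_i,\pi_t\}.$$
Multiply (9) by $s_i^k$ and sum over $i$. The term $t=0$ cancels, leaving
$$\langle\pi_k^*,\xi\rangle=-\sum_{t=1}^{k-1}\sum_i\dot s_is_i^{k-1-t}\{\eta_i,\pi_t\}.\tag{10}$$

By the Vandermonde determinant, $\pi_1,\dots,\pi_h$ have the same span as the $\eta_i$. Take the least $k\ge1$ with $\pi_k\neq0$. Then (10) is the nontrivial condition $\langle\pi_k^*,\xi\rangle=0$.

Now assume (7), and take instead the least $k\ge1$ with $\pi_k\notin\mathbb C\pi_0$. The right side of (10) again vanishes. Summing (9) over $i$ also gives $\langle\pi_0^*,\xi\rangle=0$. These two conditions on $\xi$ are independent, because $*$ is injective.

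So the projection of the solution variety to $T$ has rank at most $n-1$ everywhere, and at most $n-2$ under (7). ∎

**Proposition 6.** *The set $\mathcal V\setminus\Sigma$ is connected and dense in $\mathcal V$. For generic $g$ it contains $-\mathbf 1$.*

*Proof.* Lemma 4 involves finitely many choices of subsets and signs. Fix one, and let $l$ be the index in (b). The characters $\lambda_S$ of disjoint nonempty sets $S$ are independent.

If $l=0$, then (5) and (6) express $k+h$ such characters as smooth functions of $y_1,\dots,y_k$ and of $s$ modulo scaling. These are $k+h-1$ complex parameters.

If $l\ge1$, omit equation (5) for this $l$. Then $k-1+h$ characters are smooth functions of $y_1,\dots,y_k$ and of $s$ modulo affine maps. These are $k+h-2$ complex parameters.

Thus $\Sigma\cap\mathcal V$ is covered by finitely many smooth images of manifolds of real dimension $2|A|-2$. A generic path avoids them, which proves the first statement.

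Now take $\lambda=-\mathbf 1$. If $l=0$, Lemma 5 and (5) confine $(c_0,\dots,c_k)$ to a constructible set of codimension at least $1+k$. If $l\ge1$, they confine it to one of codimension at least $2+(k-1)$. Lemma 1 excludes both cases for generic $g$. ∎

So $\Phi$ has a single degree $\deg_A$ over $\mathcal V\setminus\Sigma$. For generic $g$ it can be computed at $-\mathbf 1$.

## 4. Proof of Theorem A

### 4.1. Tropical evaluation of the degree

A *tree* $\mathcal T$ is a maximal family of subsets of $A\cup\{0\}$ of size at least two, any two of which are nested or disjoint. It has $|A|$ members. Each $S\in\mathcal T$ is the disjoint union of two children $S',S''$, which are members or singletons. Order the labels with $0$ first, and let $S''$ be the child containing $\min S$. Define
$$\Lambda_{\mathcal T}:\mathbb R^{\mathcal T}\to\mathbb R^A,\qquad\Lambda_{\mathcal T}(\ell)_a=\sum_{S\ni a}\ell_S\langle m_a,\gamma_S\rangle .$$

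Choose $\theta\in\mathbb R^A$ near $\theta^0$, with distinct coordinates. Require it to lie outside the images of all singular $\Lambda_{\mathcal T}$, and outside the images of all coordinate hyperplanes. Put
$$\mathsf N(A)=\sum_{\mathcal T:\ \theta\in\Lambda_{\mathcal T}(\mathbb R_{>0}^{\mathcal T})}|\det\Lambda_{\mathcal T}|.$$

**Proposition 7.** *$\deg_A=\mathsf N(A)$.*

*Proof.* Choose $\lambda\in\mathcal V\setminus\Sigma$ with $\theta(\lambda)=R\theta+O(1)$, and let $R\to\infty$. Consider a solution of $\Phi=\lambda$. Its points are distinct, since labels of the same type have different $\lambda_a$.

For $t\ge0$, join $a,b\in A\cup\{0\}$ when $\rho(\zeta_a,\zeta_b)\le e^{-t}$. The connected components of size at least two, over all $t$, belong to a tree $\mathcal T$. Let $\ell_S\ge0$ be the length of the interval of $t$ for which $S$ is a component. The triangle inequality gives
$$-\log\rho(\zeta_a,\zeta_b)=\sum_{S\ni a,b}\ell_S+O(1).$$
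Hence (4) reads $R\theta=\Lambda_{\mathcal T}(\ell)+O(1)$, with a uniform error. For large $R$, our choice of $\theta$ forces $\Lambda_{\mathcal T}$ to be invertible, with
$$\Lambda_{\mathcal T}^{-1}\theta\in\mathbb R_{>0}^{\mathcal T},\qquad\ell=R\Lambda_{\mathcal T}^{-1}\theta+O(1).$$
In particular all the points tend to $0$.

Fix such a tree. The differences $\Delta_S=\zeta_{\min S'}-\zeta_{\min S''}$ are linear coordinates on $\mathbb C^A$. Define holomorphic coordinates $t_S$ by $\Delta_S=\prod_{Q\supseteq S}t_Q$. Our solution lies in the region
$$(-\log|t_S|)_S=R\Lambda_{\mathcal T}^{-1}\theta+O(1).$$
For large $R$, the regions of different trees are disjoint.

If $S$ is the smallest member containing $a$ and $b$, then $(\zeta_a-\zeta_b)/\Delta_S$ is a polynomial in $t$ with constant term $\pm1$. Therefore
$$\Phi_a=\pm g(0)^{m_a}\,F_a(t)\prod_{S\ni a}t_S^{\langle m_a,\gamma_S\rangle},$$
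where $F_a$ is smooth near $0$ and $F_a(0)=1$. The monomial map is a holomorphic covering of degree $|\det\Lambda_{\mathcal T}|$. In the coordinates $\log t_S$, the function $\log F_a$ tends to zero in $C^1$ on our region. By the contraction principle the region contains exactly $|\det\Lambda_{\mathcal T}|$ solutions, all with positive Jacobian. ∎

The trees counted by $\mathsf N(A)$ are rigid tropical disks ending at $r$. The vertex $S$ sits at $r+\sum_{Q\supseteq S}\ell_Q\gamma_Q$. The leg $0$ has direction $p$. The leg $a$ has direction $\gamma_a$ and lies in the hyperplane $\langle m_a,\cdot\rangle=\theta_a-\theta_a^0$.

Their multiplicities are the usual ones:
$$|\det\Lambda_{\mathcal T}|=\prod_a\kappa_a^{-1}\prod_{S\in\mathcal T}|\{\gamma_{S'},\gamma_{S''}\}|.\tag{11}$$
Indeed, $S\mapsto\min S'$ is a bijection $\mathcal T\to A$, so the linear forms $\theta_{S'}$ are unitriangular in the $\kappa_a\theta_a$. By skew-symmetry,
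$$\theta_{S'}(\Lambda_{\mathcal T}\ell)=\sum_{Q\supseteq S}\ell_Q\{\gamma_{S'},\gamma_Q\}.$$
This is triangular in $\ell$, with diagonal entries $\{\gamma_{S'},\gamma_{S''}\}$.

### 4.2. Broken lines

Let $\pi$ range over the partitions of $A_0$ in which each block has a single type. Let $A_\pi$ be the set of blocks, weighted by size. Put $\mu_J=(-1)^{|J|-1}(|J|-1)!$ and $\mu_\pi=\prod_{J\in\pi}\mu_J$.

We use the known expansion of theta functions in tropical disks. It comes from the method of [GPS, §§1–2]; see [CPS, §5] and, in arbitrary rank, [M1, §3]. In our notation it states
$$c_\gamma(p,r)\prod_id_i!=\sum_\pi\mu_\pi\,\mathsf N(A_\pi).\tag{12}$$

We recall the construction to fix the normalization. Introduce variables $t_a$, $a\in A_0$, with $t_a^2=0$, and put $t_J=\prod_{a\in J}t_a$. In the wall functions replace $z^{e_i}$ by $\sum_{\tau(a)=i}t_az^{e_i}$. The left side of (12) is then the coefficient of $t_{A_0}z^{p+\gamma}$ in the theta function. Moreover,
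$$\log\Big(1+\sum_{\tau(a)=i}t_az^{e_i}\Big)=\sum_{\emptyset\ne J\subset\tau^{-1}(i)}\mu_Jt_Jz^{|J|e_i}.$$

Define derivations by $H_\eta z^v=\{\eta,v\}z^{v+\eta}$. The $i$-th initial wall splits into walls with logarithms $\mu_Jt_JH_{|J|e_i}/(|J|\delta_i)$. Small generic translations of these walls do not change the theta function at $r$.

In the completion of the translated diagram, two walls $aH_\eta$ and $a'H_{\eta'}$ that meet emit one wall $aa'|\{\eta,\eta'\}|H_{\eta+\eta'}$, in the direction $-\eta-\eta'$. A broken line with exponent $v$ that bends at $aH_\eta$ acquires the factor $a|\{\eta,v\}|z^\eta$. Tracing each wall back to the initial walls turns broken lines into the trees above, weighted by $\mu_\pi$ times (11). This is (12).

### 4.3. Inclusion–exclusion

The case $\gamma=0$ follows from Lemma 2, so let $\gamma>0$. Take $g$ generic. Let $\nu_\pi$ be the signed count of solutions of $\Phi=-\mathbf 1$ for $A_\pi$ with distinct points.

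In an arbitrary solution for $A_\pi$, points of the same type may coincide. Such a solution is the same thing as a solution with distinct points for a coarser partition $\pi'\ge\pi$.

The map $\Phi$ for $A_\pi$ sends the corresponding diagonal to the diagonal, and restricts there to the map for $A_{\pi'}$. If $a,b$ have type $i$, then $\Phi_a-\Phi_b=u^{m_i}(\zeta_a)-u^{m_i}(\zeta_b)$. So at a point where $\zeta_a=\zeta_b$,
$$d(\Phi_a-\Phi_b)=(u^{m_i})'(\zeta_a)\,d(\zeta_a-\zeta_b).$$
By (G), the induced map on normal spaces is complex-linear and invertible. Hence the solution is nondegenerate, with the same sign for $A_\pi$ as for $A_{\pi'}$.

By Proposition 6 there are finitely many solutions, and by Proposition 7
$$\mathsf N(A_\pi)=\sum_{\pi'\ge\pi}\nu_{\pi'}.$$
Let $\hat0$ be the partition into singletons. The Möbius function of the partition lattice satisfies $\mu(\hat0,\pi)=\mu_\pi$. Möbius inversion and (12) give
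$$\nu_{\hat0}=\sum_\pi\mu_\pi\mathsf N(A_\pi)=c_\gamma(p,r)\prod_i d_i!.$$
Lemma 2 completes the proof. ∎

## 5. Proof of Theorem B

### 5.1. The compactification

Put $X^\circ=X\setminus D$, a smooth affine variety. In full rank, the upper cluster algebra equals $\bigcap_i\mathcal O(\mathcal A_i)=\mathcal O(\mathcal A)$ [BFZ, Corollary 1.9 and Lemma 4.1]. Inverting the $x_j$, $j\neq i$, shows that $\mathcal A_i$ is open in $X^\circ$. The complement $X^\circ\setminus\mathcal A$ has codimension at least two, since removing a divisor would enlarge the ring of functions.

The form $\Omega=\bigwedge_jd\log x_j$ is regular and nowhere zero on $\mathcal A$, hence on $X^\circ$. Being logarithmic, it has at most simple poles. So $\operatorname{div}\Omega+D$ is effective and linearly trivial, and $\operatorname{div}\Omega=-D$. This has two consequences.

* Since $\Omega$ has constant phase on $L_r$, a disk $u$ has Maslov index $2\,u\cdot D$ [Au, Lemma 3.1].
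* A divisorial valuation along which $\Omega$ has a pole is toric [GHK, §1]. So there is a dense open $D_l^\circ\subset D_l$ such that $T\cup D_l^\circ$ is open both in $X$ and in the toric variety of the ray $\mathbb R_{\ge0}p_l$.

The closed set $Y=X\setminus(\mathcal A\cup\bigcup_lD_l^\circ)$ has codimension at least two.

### 5.2. Part 1

Let $\mathcal H$ be the set of holomorphic maps $u:\overline{\mathbb D}\to X$ of class $W^{3,2}$ with $u(S^1)\subset T$ and $u^*D=[0]$. Without a boundary condition, $\bar\partial$ is surjective on the disk. So $\mathcal H$ is a separable Hilbert manifold, whose tangent vectors are the holomorphic sections of $u^*T_X(-\log D)$.

Let $\Pi:\mathcal H\to\mathcal G$ send $u$ to the unique $g$ satisfying (1). By Riemann–Roch, $\Pi$ is Fredholm of index $0$.

*Step 1: $n_\beta$ is a local degree of $\Pi$.* Rational curves of Chern number one are not free, so they lie in a proper subvariety. The torus $L_r$ is Zariski dense, so we can choose $x\in L_r$ outside that subvariety.

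A holomorphic disk of Maslov index two meets $D$ once, transversally at a smooth point. Given a boundary marked point, it therefore has a unique parametrization in $\mathcal H$ with that point at $1$. So $\Pi^{-1}(x)$ is the moduli space of such disks through $x$. By monotonicity, the only possible degeneration is a constant disk with a sphere of Chern number one through $x$. We have excluded this, so $\Pi^{-1}(x)$ is compact.

The number $n_\beta$ is the signed count of solutions in class $\beta$ after a small generic perturbation of the complex structure $J$. Perturbing $g$ instead gives the same count near $\Pi^{-1}(x)$, by the cobordism associated with a short generic path of pairs $(J,g)$.

*Step 2: for generic $g$, $\Pi^{-1}(g)=\bigsqcup_{l,\gamma}\mathcal M(p_l,\gamma;g)$.* Holomorphic bundles on the disk are trivial. So evaluation at $\zeta\neq0$ is a submersion $\mathcal H\to X$, and evaluation at $0$ is a submersion to the smooth locus of $D$.

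Stratify $Y$ and $Y\cap D$ by smooth subvarieties. The pairs $(u,\zeta)$ with $\zeta\ne0$ and $u(\zeta)$ in a stratum form a manifold on which $\Pi$ has index at most $2-4=-2$. The maps with $u(0)$ in a stratum of $Y\cap D$ form a manifold on which $\Pi$ has index at most $-2$. By Sard–Smale, for generic $g$ every $u\in\Pi^{-1}(g)$ misses $Y$. It then lies in some $\mathcal M(p_l,\gamma;g)$.

Conversely, $u\in\mathcal M(p_l,\gamma;g)$ extends with $u(0)\in D_l^\circ$, unless its leading coefficient $c_0$ lies in a fixed proper subvariety of $T$. Lemma 1, applied to this condition together with $c_a^{m_a}=-1$, excludes that for generic $g$.

For these disks $u^*T_X(-\log D)=\mathcal E$, so the signs are those of Theorem A.

*Step 3: these disks lie near $\Pi^{-1}(x)$.* Fix $l$ and $\gamma$. Let $g_\nu\to x$ be generic, and let $u_\nu\in\mathcal M(p_l,\gamma;g_\nu)$. By Lemma 3 and (3), a subsequence converges near $S^1$. The areas are bounded, by Stokes' theorem and $u_\nu\cdot D=1$.

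Gromov compactness in the interior gives a stable limit of Maslov index two through $x$. By Step 1 it has no bubbles. So the subsequence converges to a point of $\Pi^{-1}(x)$.

Steps 1–3 and Theorem A now give
$$\sum_{\beta\cdot D_l=1,\ \partial\beta=p_l+\gamma}n_\beta=c_\gamma(p_l,r),$$
and Step 2 shows that no other classes contribute. ∎

### 5.3. Part 2

Call $\phi$ a *Kähler potential* if $\phi=-\log\|s_D\|^2$ for a positively curved metric on $\mathcal O(D)$. Normalize $d^c$ so that $\omega=dd^c\phi$ represents $c_1(X)$. For a disk with boundary in $X^\circ$, the Poincaré–Lelong formula gives
$$\int u^*\omega=u\cdot D+\int_{\partial u}d^c\phi.\tag{13}$$
So it suffices to find a Kähler potential with $d\phi=0$ at every point of $L_r$.

A maximal green sequence implies that all theta functions on $\mathcal A$ are regular functions [GHKK, Proposition 0.14]. In particular, for each $i\in I$ there is $f_i\in\mathcal O(X^\circ)$ such that $x_if_i$ is a polynomial in the $x^{m_j}$ with constant term $1$.

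Put $F=\prod_{i\in I}x_if_i$. If all $\langle m_i,r\rangle$ are large, then $|1-F|<\frac12$ on a compact neighbourhood $K\subset T$ of $L_r$. Put
$$\tilde x_j=e^{r_j}x_j,\qquad h_j=\tilde x_j^{-1}\big(1-(1-F)^k\big).$$
Each $h_j$ is regular on $X^\circ$, because $x_j$ divides $F$. On $K$ we have $h_j\to\tilde x_j^{-1}$ as $k\to\infty$.

Fix a Kähler potential $\phi_*$, and let $d$ bound the pole orders of the $\tilde x_j$ and $h_j$ along $D$. For $\epsilon>0$,
$$\phi=\frac1d\log\Big(\sum_j\big(|\tilde x_j|^2+|h_j|^2\big)+\epsilon e^{d\cdot\phi_*}\Big)$$
is a Kähler potential. Take $k$ large and then $\epsilon$ small. Then $d\cdot\phi$ is arbitrarily $C^2$-close on $K$ to
$$\varphi=\log\sum_j\big(|\tilde x_j|^2+|\tilde x_j|^{-2}\big).$$
The function $\varphi$ is strictly plurisubharmonic and critical along $L_r$.

Let $\chi$ be a fixed cutoff function supported in $K$ and equal to $1$ near $L_r$. Then $\phi+\chi(\varphi/d-\phi)$ is the required Kähler potential. ∎

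## 6. Flag varieties

### 6.1. Proof of Theorem C

**The hypotheses of Theorem B.** Let $w$ be the longest minimal coset representative for $P$. The unipotent cell $U^-\cap BwB$ embeds in $X=G/P$ as the open projected Richardson variety. Its complement is a reduced anticanonical divisor [KLS, §5]. Its coordinate ring is an upper cluster algebra of full rank [BFZ, FO], and it has a seed with a maximal green sequence [SW]. So Theorem B applies.

**The tori $N_{\mathsf s}$.** We recall their construction [An, HK, CKKP1]. Embed $X$ by sections $f_b$ of $\mathcal O(dD)$ whose lowest terms $x^{v_b}$ generate the value semigroup. Here "lowest" refers to a total order on $M$ in which all $m_i>0$.

One then chooses a weight $\varpi\in N$ that reproduces this order on a sufficiently large finite set. We include in this set $0$, the $m_i$ and all exponents of the $f_b$. Thus $\varpi\in C^+$.

The fibre $X_t$ of the toric degeneration is the closure of the image of
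$$\iota_t:T\to\mathbb P,\qquad x\mapsto\big[t^{-\langle v_b,\varpi\rangle}f_b(t^\varpi x)\big]_b .$$
These maps extend holomorphically to $t=0$, where $\iota_0$ parametrizes the open orbit of $X_0$. Hence they trivialize the family near any compact subset of that orbit.

Parallel transport for the Fubini–Study form gives a smooth family of Lagrangian tori $N_t\subset X_t$, $0\le t\le1$. Here $N_0=\iota_0(L_{r_0})$ for some $r_0$, and $N_1=N_{\mathsf s}$. For $t>0$ the pairs $(X_t,N_t)$ are symplectomorphic and monotone.

Work in the coordinates $\iota_t$ near $L_{r_0}$. The normalized Fubini–Study potentials $\phi_t$ converge smoothly to $\phi_0$, and $N_t$ converges smoothly to $L_{r_0}$. For small $t$, disks on $N_t$ therefore have Maslov index $2\,u\cdot D$. Since $X$ is simply connected, (13) shows that monotonicity is equivalent to exactness of $d^c\phi_t|_{N_t}$. Letting $t\to0$, we find that $d^c\phi_0|_{L_{r_0}}$ is exact.

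Let $\chi$ be a cutoff function equal to $1$ near $L_{r_0}$. For small $t$, the function $\phi_t+\chi(\phi_0-\phi_t)$ is a Kähler potential for which $L_{r_0}$ is monotone. The Moser isotopy between the two Kähler forms is $C^1$-small. It carries $N_t$ to the graph of a small closed one-form over $L_{r_0}$. This form is exact, because both tori are monotone.

In the original coordinates, $(X,N_{\mathsf s})$ is therefore symplectomorphic to $(X,L_r)$, where $r=r_0+\varpi\log(1/t)\in C^+$. The two tori are also smoothly isotopic. Theorem B(1) gives the disk potential.

**The basic affine space.** Let $\tilde L\subset G/U$ be the compact torus bundle over $N_{\mathsf s}\subset G/B$ considered in [K]. Each disk class $\beta$ has a unique lift $\beta^\sharp$, and the disk potential of $\tilde L$ is
$$\sum_\beta n_\beta z^{\partial\beta^\sharp}.$$
This is [K, Corollary 2.16] when the complex structure is regular, the case in which the potential is defined there. In general we take it as the definition. The class $\partial\beta^\sharp$ is topological, so we may compute it over $L_r$.

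The seed extends to a cluster $(\tilde x_j)$ on $G/U$, with $\operatorname{rank}G$ further frozen variables and exchange rows $\tilde m_i$. Its variables are homogeneous for the torus $B/U$, and $\tilde x^{\tilde m_i}$ is the pullback of $x^{m_i}$. The winding numbers of the $\tilde x_j$ give coordinates on $H_1(\tilde L)$.

The components $D_f$ of $D$ correspond to the frozen variables $\tilde x_f$, and $\operatorname{ord}_{D_f}\tilde x_j=\delta_{fj}$. This holds for the initial generalized minors, which are distinct irreducible functions. Mutation preserves it, because $\operatorname{ord}_{D_f}$ is a monomial valuation and $\tilde x_f$ occurs in at most one term of each exchange binomial.

By the argument principle, the lift of a disk in $\mathcal M(p_f,\gamma;g)$ has boundary class $e_f+\gamma$. So the potential of $\tilde L$ is
$$\sum_f\sum_\gamma c_\gamma(p_f,r)\,z^{e_f+\gamma}.$$
By (12), for $r\in C^+$ the number $c_\gamma(p,r)$ depends only on the mutable part of the exchange matrix and on the numbers $\langle m_i,p\rangle$. We have
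$$\langle m_i,p_f\rangle=\operatorname{ord}_{D_f}x^{m_i}=\langle\tilde m_i,e_f\rangle.$$
So the inner sum is the theta function $\vartheta_{e_f}$ of the extended seed. Their sum is the GHKK superpotential of $G/U$. ∎

**Example.** For $Sp_4/B$ and the word $(1,2,1,2)$, with Cartan entry $a_{12}=-2$, we have $m_1=(0,-1,1,0)$ and $m_2=(2,0,-2,1)$. The $p_l$ are $e_4$, $e_3$, $-e_1-e_3$ and $-e_2-e_4$. Hence
$$W=z_4+z_3\big(1+2z_2+z_2^2+z_1z_2^2\big)+\frac{1+z_1}{z_1z_3}+\frac{1+z_2}{z_2z_4}.$$
The term $2z_2z_3$ is not a vertex of the Newton polytope, so a sum over facets would miss it. The constant terms of $W^2$ and $W^4$ are $4$ and $84$. They agree with the regularized quantum period, as [T] requires.

### 6.2. Proof of Corollary D

The $D_l$ include the Schubert divisors, so they generate $H^2(G/P;\mathbb Z)$. Hence $\beta$ is determined by $\partial\beta$ and the numbers $\beta\cdot D_l$. By Theorem B, each nonzero $n_\beta$ is therefore a coefficient of a theta function, and is positive.

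By [CKKP1], the convex hull of $\{\partial\beta:n_\beta\ne0\}$ contains a multiple of the polar dual of the centred Newton–Okounkov polytope. So it contains $0$ in its interior. On the positive real locus, $W_1$ is then proper and has positive definite Hessian in $\log z$. Its minimum is a nondegenerate critical point (Galkin's conifold point).

We use two standard facts of monotone Floer theory [Sh, §§2 and 4]. A $B$-field inserts the weights $\prod_l q_l^{u\cdot D_l}$. These are multiplicative under gluing and do not affect the proofs.

* A critical point $z$ of $W_q$ gives an object with nonzero Floer cohomology. The closed–open map is a unital ring homomorphism sending $[D_l]$ to $q_l\partial_{q_l}W_q(z)\cdot1$.
* If $\lambda$ is a simple eigenvalue of quantum multiplication by $c_1$, then any nonzero object with potential value $\lambda$ split-generates the $\lambda$-summand of the Fukaya category.

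The first fact gives non-displaceability.

Now let $P=B$. Let $Q$ be the torus of parameters $(q_l)$, and let $\mathcal S\to Q$ be the spectrum of small quantum cohomology. It is finite and flat of degree $\dim H^*(G/B)$. It is also reduced and irreducible. Indeed, by the theorem of Peterson and Lam–Shimozono [LS], $QH^*(G/B)$ with its quantum parameters inverted is a localization of the homology of the affine Grassmannian, which is a polynomial ring over $\mathbb C$.

Let $\mathcal Z$ be the variety of pairs $(z,q)$ with $z$ a nondegenerate critical point of $W_q$. It is nonempty and étale over $Q$. Divisors generate $QH^*(G/B)$, so the closed–open map defines a morphism $\mathcal Z\to\mathcal S$ over $Q$. Since $\mathcal S$ is irreducible, this morphism is dominant. So for generic $q$, every point of the reduced fibre $\mathcal S_q$ comes from a critical point.

Along a local branch of $\mathcal Z$, the critical value $\lambda(q)$ is the value of $c_1$, and $q_l\partial_{q_l}\lambda$ is the value of $[D_l]$. Different sheets of $\mathcal S$ therefore give different functions $\lambda(q)$. So for generic $q$ all eigenvalues of $c_1$ are simple, and each is the potential value of a nonzero object supported on $N_{\mathsf s}$. The second fact completes the proof. ∎

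## References

* [AB] H. Argüz, P. Bousseau, *Fock–Goncharov dual cluster varieties and Gross–Siebert mirrors*, arXiv:2206.10584.
* [An] D. Anderson, *Okounkov bodies and toric degenerations*, Math. Ann. (2013).
* [Au] D. Auroux, *Mirror symmetry and T-duality in the complement of an anticanonical divisor*, J. Gökova Geom. Topol. (2007).
* [BCHL] S. Bardwell-Evans, M.-W. Cheung, H. Hong, Y.-S. Lin, *Scattering diagrams from holomorphic discs in log Calabi–Yau surfaces*, arXiv:2110.15234.
* [BFZ] A. Berenstein, S. Fomin, A. Zelevinsky, *Cluster algebras III*, Duke Math. J. (2005).
* [BGM] P. Belmans, S. Galkin, S. Mukhopadhyay, *Graph potentials and symplectic geometry of moduli spaces of vector bundles*, arXiv:2206.11584.
* [Ca] M. Castronovo, *Exotic Lagrangian tori in Grassmannians*, arXiv:1910.10888.
* [CKKP1] Y. Cho, M. Kim, Y. Kim, E. Park, *Cluster algebras and monotone Lagrangian tori*, arXiv:2401.00252.
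* [CKKP2] Y. Cho, M. Kim, Y. Kim, E. Park, *Newton–Okounkov bodies of partial flag varieties via cluster algebras*, arXiv:2606.08570.
* [CKLP] Y. Cho, Y. Kim, E. Lee, K.-D. Park, *Small toric resolutions of toric varieties of string polytopes with small indices*, Commun. Contemp. Math. (2023).
* [CO] C.-H. Cho, Y.-G. Oh, *Floer cohomology and disc instantons of Lagrangian torus fibers in Fano toric manifolds*, Asian J. Math. (2006).
* [CPS] M. Carl, M. Pumperla, B. Siebert, *A tropical view on Landau–Ginzburg models*, Acta Math. Sin. (2024).
* [FO] N. Fujita, H. Oya, *Newton–Okounkov polytopes of Schubert varieties arising from cluster structures*, arXiv:2002.09912.
* [FOOO] K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, *Lagrangian Intersection Floer Theory*, AMS/IP (2009).
* [GHK] M. Gross, P. Hacking, S. Keel, *Birational geometry of cluster algebras*, Algebr. Geom. (2015).
* [GHKK] M. Gross, P. Hacking, S. Keel, M. Kontsevich, *Canonical bases for cluster algebras*, J. Amer. Math. Soc. (2018).
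* [GM] S. Galkin, G. Mikhalkin, *Singular symplectic spaces and holomorphic membranes*, Eur. J. Math. (2022).
* [GPS] M. Gross, R. Pandharipande, B. Siebert, *The tropical vertex*, Duke Math. J. (2010).
* [HK] M. Harada, K. Kaveh, *Integrable systems, toric degenerations and Okounkov bodies*, Invent. Math. (2015).
* [K] Y. Kim, *Lifting holomorphic disks from flag varieties to basic affine spaces*, arXiv:2608.15571.
* [KLS] A. Knutson, T. Lam, D. Speyer, *Projections of Richardson varieties*, J. Reine Angew. Math. (2014).
* [KY] S. Keel, T. Y. Yu, *The Frobenius structure theorem for affine log Calabi–Yau varieties containing a torus*, Ann. of Math. (2023).
* [LS] T. Lam, M. Shimozono, *Quantum cohomology of $G/P$ and homology of affine Grassmannian*, Acta Math. (2010).
* [M1] T. Mandel, *Scattering diagrams, theta functions, and refined tropical curve counts*, J. London Math. Soc. (2021).
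* [M2] T. Mandel, *Theta bases and log Gromov–Witten invariants of cluster varieties*, Trans. Amer. Math. Soc. (2021).
* [NNU] T. Nishinou, Y. Nohara, K. Ueda, *Toric degenerations of Gelfand–Cetlin systems and potential functions*, Adv. Math. (2010).
* [NU] Y. Nohara, K. Ueda, *Potential functions on Grassmannians of planes and cluster transformations*, arXiv:1711.04456.
* [PT] J. Pascaleff, D. Tonkonog, *The wall-crossing formula and Lagrangian mutations*, Adv. Math. (2020).
* [Sh] N. Sheridan, *On the Fukaya category of a Fano hypersurface in projective space*, Publ. Math. IHÉS (2016).
* [SW] L. Shen, D. Weng, *Cluster structures on double Bott–Samelson cells*, Forum Math. Sigma (2021).
* [T] D. Tonkonog, *String topology with gravitational descendants, and periods of Landau–Ginzburg potentials*, arXiv:1801.06921.
* [VW] S. Venugopalan, C. Woodward, *Tropical disk potential for almost toric manifolds*, arXiv:2604.03161.
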